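\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\An{\mathcal A}
\newcommand\FF{\mathcal F}
\newcommand\HH{\mathcal H}
\newcommand\OO{\mathcal O}
\newcommand\DD{\mathcal D}
\newcommand\XX{\mathfrak X}
\newcommand\Hom{\textnormal{Hom}}
\newcommand\Aut{\textnormal{Aut}}
\newcommand\Ad{\textnormal{Ad}}
\newcommand\SL{\textnormal{SL}}
\newcommand\PSL{\textnormal{PSL}}
\newcommand\inte{\operatorname{int}}
\newcommand\re{\operatorname{Re}}

\begin{document}

\title{Islands of Anosov free groups}
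\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space of Schottky groups of a given rank in $\PSL(2,\C)$ is connected. We show
that in every complex simple Lie group of higher rank, the space of Anosov
representations of a free group of large rank has infinitely many components, even
up to change of basis.
\end{abstract}

\maketitle

\section{Free groups and flags}

Let $G$ be a connected complex simple Lie group, and let $\Theta$ be a nonempty set of
simple roots. A representation $\rho$ of the free group $F_k$ in $G$ is
{\em $\Theta$-Anosov} if there are $c,C>0$ so that
$$\beta\bigl(\kappa(\rho(\gamma))\bigr)\ge c|\gamma|-C
\quad\text{for all }\gamma\in F_k,\ \beta\in\Theta,$$
where $\kappa$ is the Cartan projection and $|\gamma|$ is word length. It is
{\em Borel Anosov} if this holds for every simple root. For $G=\SL(d,\C)$ the condition
says that certain ratios of consecutive singular values of $\rho(\gamma)$ grow
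exponentially in $|\gamma|$. The $\Theta$-Anosov representations form an open subset
$\An_\Theta(k)$ of $\Hom(F_k,G)=G^k$, invariant under $\Aut(F_k)$.

The usual examples come from ping-pong: take $k$ loxodromic elements whose $2k$
attracting and repelling flags are pairwise transverse, and raise them to a high
power. Transversality fails only in real codimension two, so these examples all lie
in one component of $\An_\Theta(k)$. There are many other components.

\begin{theorem}[Islands]\label{theorem:islands}
Suppose $G$ has rank at least $2$. There is a $k_0$ so that for every $k\ge k_0$ and
every nonempty $\Theta$, the connected components of $\An_\Theta(k)$ fall into
infinitely many $\Aut(F_k)$-orbits.
\end{theorem}

In the components we construct, a free factor of the group can hardly move. Write
$\XX(F_r)=\Hom(F_r,G)/\!\!/G$ for the character variety, and regard $F_r$ as the
subgroup of $F_k$ generated by the first $r$ generators. {\em Zariski dense} will
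always mean Zariski dense in $G$ as a real algebraic group.

\begin{theorem}[Locking]\label{theorem:locking}
Suppose $G$ is simply connected of rank at least $2$, and let $\alpha$ be a simple
root. There are $2\le r<k_0$ and a Zariski dense Borel Anosov representation $\rho_*$
of $F_r$ with the following property. For every $k\ge k_0$ and every neighborhood
$\mathcal U$ of $[\rho_*]$ in $\XX(F_r)$, some component of
$\An_{\lbrace\alpha\rbrace}(k)$ contains a Borel Anosov representation, and consists of
representations whose restrictions to $F_r$ have their characters in $\mathcal U$.
\end{theorem}

For example, there are Anosov free subgroups of $\SL(3,\C)$ which cannot be deformed
through Anosov groups into $\SL(3,\R)$, $\textnormal{SU}(2,1)$, or any other proper real
algebraic subgroup. Nor can their generators all be made long.

\begin{remark}[Schottky space]
The hypothesis on the rank of $G$ is necessary. The Anosov free subgroups of
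$\PSL(2,\C)$ are the convex cocompact ones. These are Schottky groups by a theorem of
Maskit \cite{Maskit}, and the space of marked Schottky groups of rank $k$ is connected;
see Chuckrow \cite{Chuckrow}. Theorem~\ref{theorem:islands} says that this classical
connectivity theorem fails for every other complex simple Lie algebra, and for every
flavor of the Anosov condition.
\end{remark}

\subsection{Components of Anosov spaces}

Anosov representations were introduced by Labourie \cite{Labourie} and
Guichard--Wienhard \cite{GW}. The definition above is equivalent to theirs by
Kapovich--Leeb--Porti \cite{KLP} and Bochi--Potrie--Sambarino \cite{BPS}. The general
problem of understanding the set of components of the space of Anosov representations
is Question~22 of Wienhard \cite{Wienhard}.

Most work on this problem concerns real Lie groups and surface groups. There components
are distinguished by characteristic classes (Guichard--Wienhard \cite{GW_invariants}),
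by orientations of flags (Stecker--Treib \cite{Stecker_Treib}), by signs of eigenvalues
(Kim--Kuessner \cite{Kim_Kuessner}) or by the homotopy class of the limit curve.
Kassel and Nolte \cite{Kassel_Nolte} have recently related several of these invariants
to one another. None of them helps for a free group in a complex group: the
representation variety is connected, eigenvalues have no signs, and the limit set is a
Cantor set. As far as we know, no $\An_\Theta(k)$ with $G$ complex was previously known
to be disconnected.

Rather than use an invariant, we enclose a component with a wall of representations
whose limit sets are forced to collide. Walls of stable intersections are used in this
way in one complex dimensional families of iterated function systems by Calegari, Koch
and Walker \cite{CKW} and by Calegari \cite{Calegari}. Our intersections come from a
{\em blender} in the sense of Bonatti and D\'\i az \cite{Bonatti_Diaz}, which we obtain
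from the usual covering property (see e.g.\/ \cite{BKR}). To close the wall in all
directions at once we create new coincidences from an old one by varying a ratio of
logarithms of eigenvalues. This device is familiar from the work of Gonchenko,
Shilnikov and Turaev on homoclinic tangencies \cite{GST}. The two substantial results
we quote are the combination theorem of Dey and Kapovich \cite{Dey_Kapovich} and
Benoist's theorem on limit cones \cite{Benoist}.

\section{Building an island}

The construction has four steps:
\begin{enumerate}
\item{find an Anosov free group whose limit set stably meets every hyperplane in a
certain circle of hyperplanes, the {\em ring};}
\item{enlarge the group so that many limit points are surrounded by arbitrarily small
copies of the ring, with gaps between them;}
\item{perturb the group so that several hyperplanes each pass through more of these
points than they generically could, and so that these coincidences determine the group
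locally; and}
\item{push each of these hyperplanes into the gaps, and make it the attracting
hyperplane of a new generator.}
\end{enumerate}
In an Anosov deformation the new hyperplanes cannot cross the rings. So the
coincidences continue to hold approximately, and the old generators are stuck.

Passing to the universal cover of $G$ replaces $\An_\Theta(k)$ by a finite cover,
equivariantly for $\Aut(F_k)$. So from now on $G$ is simply connected, of rank at
least $2$, and $\alpha$ is a fixed simple root. Little is lost by thinking of
$\SL(3,\C)$, where a flag is a point on a line in the projective plane.

\subsection{Points, hyperplanes and pencils}\label{subsection:pencils}

We begin with some standard facts. A {\em flag} is a point of the full flag manifold
$\FF$ of $G$. For a simple root $\beta$ let $V_\beta$ be the corresponding fundamental
representation. The stabilizer of a flag $Y$ fixes a unique point $p_\beta(Y)$ and a
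unique hyperplane $H_\beta(Y)\ni p_\beta(Y)$ of $\mathbb P(V_\beta)$. The $p_\beta$
together embed $\FF$ in a product of projective spaces, and so do the $H_\beta$. Flags
$Y,Y'$ are {\em transverse} if $p_\beta(Y)\notin H_\beta(Y')$ for all $\beta$; this
relation is symmetric. Two sets of flags are transverse if each flag of one is
transverse to each flag of the other.

We drop the subscript when $\beta=\alpha$. The hyperplanes $H(Y)$ form a homogeneous
projective manifold $X\subset\mathbb P(V^*)$. We write $m$ for its dimension, so that
$m\ge2$.

A transverse pair $(P,Q)$ determines a maximal torus, with $p(P)$ spanned by a vector
$e_1$ of highest weight $\varpi$. The weight $\varpi-\alpha$ has multiplicity one, with
weight vector $e_2$. Every other weight is obtained from $\varpi-\alpha$ by subtracting
simple roots, at least one of which is not $\alpha$. Let $V'\ne0$ be the sum of these
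other weight spaces, and let $e_1^*,e_2^*$ be the dual forms vanishing on $V'$. Then
$H(Q)=\ker e_1^*$.

The projective line $L(P)$ through $e_1,e_2$ depends only on $P$, and the pencil
$L^*(Q)$ spanned by $e_1^*,e_2^*$ depends only on $Q$. Each hyperplane of $L^*(Q)$ meets
$L(P)$ in one point, and this identifies $L^*(Q)$ with $L(P)$. Using the copy of $\SL_2$
belonging to $\alpha$, we may move $p(P)$ anywhere in $L(P)$ without changing the other
$p_\beta(P)$. Likewise we may move $H(Q)$ anywhere in $L^*(Q)$ without changing the other
$H_\beta(Q)$. If $p(Y)\notin H(Q)$ we write
$$Q\vee Y:=\text{the unique hyperplane of }L^*(Q)\text{ containing }p(Y).$$
Thus $Q\vee P=\ker e_2^*$, which does not contain $L(P)$.

An element $g$ of this torus is {\em loxodromic}, with attracting flag $P$ and repelling
flag $Q$, if $|\beta(g)|>1$ for all simple $\beta$. Its {\em multiplier} is
$\mu=\alpha(g)^{-1}$. Up to a scalar, $g$ acts by $1$ on $e_1$, by $\mu$ on $e_2$, and
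with eigenvalues of modulus less than $|\mu|$ on $V'$.

{\em Generic} means outside a countable union of proper subvarieties of an irreducible
variety; generic points are dense. The flags $F$ with $p_\beta(Y)\in H_\beta(F)$ form a
Schubert divisor. It is irreducible, its equation vanishes on it to first order, and it
determines both $\beta$ and $p_\beta(Y)$. Hence
\begin{equation}\label{equation:generic}
\begin{gathered}
\text{if $p(Y')\ne p(Y)$, then a generic flag $F$ with $p(Y)\in H(F)$}\\
\text{is transverse to $Y'$.}
\end{gathered}
\end{equation}
The same statements hold with the roles of $p$ and $H$ exchanged.

Finally we recall the basic properties of a Borel Anosov representation $\rho$ of a free
group $\Gamma$; see \cite{GW,KLP,BPS}. We usually suppress $\rho$ from the notation.
There is an equivariant map $\xi:\partial\Gamma\to\FF$, jointly continuous in $\rho$ and
the point, which takes distinct points to transverse flags. Its image is the {\em limit
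set}. Each $\gamma\ne1$ is loxodromic, with attracting and repelling flags
$\xi(\gamma^\pm)$. If $\gamma_n\to x$ and $\gamma_n^{-1}\to y$ in $\partial\Gamma$, then
on each $V_\beta$ the $\gamma_n$ converge up to scale to a map of rank one, with image
$p_\beta(\xi(x))$ and kernel $H_\beta(\xi(y))$. Restrictions to finitely generated
subgroups are again Borel Anosov, with the restricted boundary map.

If $\rho$ is only $\lbrace\alpha\rbrace$-Anosov then $p(\xi(x))$ and $H(\xi(x))\in X$ are
still defined and continuous in $\rho$, and $p(\xi(x))\notin H(\xi(y))$ for $x\ne y$.

We say that $x\in\partial\Gamma$ {\em lies on} a hyperplane $H$ if $p(\xi(x))\in H$, and
that $H$ is {\em free} if no point lies on it. For a reduced word $w$, the set of
infinite reduced words beginning with $w$ is denoted $[w]\subset\partial\Gamma$.

\subsection{Adding generators}

All our Anosov groups come from the following result, which is Theorem~A of
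\cite{Dey_Kapovich}.

\begin{theorem}[Dey--Kapovich]\label{theorem:DK}
Let $A,B\subset\FF$ be transverse compact sets with nonempty interior, and let
$\Gamma_A,\Gamma_B$ be Borel Anosov subgroups. Suppose nontrivial elements of $\Gamma_A$
take $B$ into $\inte A$, and nontrivial elements of $\Gamma_B$ take $A$ into $\inte B$.
Then the group they generate is Borel Anosov, and is the free product
$\Gamma_A*\Gamma_B$.
\end{theorem}

\begin{lemma}[New generators]\label{lemma:adding}
Let $\Gamma$ be a Borel Anosov free group with limit set $\Lambda$.
\begin{enumerate}
\item{The $\Gamma$-translates of a generic finite list of flags are pairwise
transverse.}
\item{Let $P_1,Q_1,\dots,P_n,Q_n$ be flags transverse to $\Lambda$ whose translates are
pairwise transverse. Let $B_i^+$ and $B_i^-$ be neighborhoods of $P_i$ and $Q_i$, and let
$h_i$ be loxodromic with attracting flag $P_i$ and repelling flag $Q_i$. After replacing
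the $h_i$ by any sufficiently high powers, we obtain a Borel Anosov representation of
the free group $\Gamma*\langle h_1,\dots,h_n\rangle$ with
$\xi([h_i^{\pm1}])\subset\inte B_i^\pm$.}
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) it is enough to find, for each $\gamma\ne1$, one flag $Y$ transverse to
$\gamma Y$. Let $U$ be the unipotent radical of the stabilizer of $\xi(\gamma^-)$. Since
$\gamma$ is loxodromic, every element of $\gamma U$ is conjugate to $\gamma$. Since
$\gamma U\xi(\gamma^+)$ is dense in $\FF$, some such element takes $\xi(\gamma^+)$ to a
flag transverse to it.

For (2), shrink the $B_i^\pm$ to compact neighborhoods which are transverse to each
other and to $\Lambda$, and let $B$ be their union. As $\gamma\to\infty$ the sets
$\gamma B$ shrink, and accumulate only on $\Lambda$. So all but finitely many are
transverse to $B$, and after shrinking $B$ again this holds for all $\gamma\ne1$. The set
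$\Lambda\cup\bigcup_{\gamma\ne1}\gamma B$ is compact, so it has a compact neighborhood
$A$ transverse to $B$. High powers of $h_i^{\pm1}$ take $A\cup(B-B_i^\mp)$ into
$\inte B_i^\pm$. Now adjoin the $h_i$ one at a time, applying Theorem~\ref{theorem:DK} to
the sets $A\cup\bigcup_{j<i}(B_j^+\cup B_j^-)$ and $B_i^+\cup B_i^-$.

A cyclically reduced word beginning with $h_i^{\pm1}$ takes $B_i^\pm$ into itself, so its
attracting flag lies there. The attracting points of such words are dense in
$[h_i^{\pm1}]$.
\end{proof}

\subsection{The ring}

\begin{proposition}[Ring]\label{proposition:ring}
There are a Borel Anosov representation $\rho_0$ of a free group
$\Gamma_0=\langle s_1,\dots,s_N\rangle$ of rank $N\ge2$, flags $P,P',Q$ transverse to its
limit set $\Lambda_0$, and an open set $Z\subset\mathbb P(V^*)$, so that $P$ and $P'$ are
transverse to $Q$, and
\begin{enumerate}
\item{for every $\rho$ near $\rho_0$, no hyperplane of $Z$ is free;}
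\item{some round circle in $L^*(Q)$ lies in $Z$ and separates $Q\vee P$ from $H(Q)$;
and}
\item{the hyperplanes $Q\vee P$, $Q\vee P'$ and $Q\vee s_jP'$ are all defined and free.}
\end{enumerate}
\end{proposition}

The group will be a subgroup of $\langle a,b\rangle$. Here $b$ is a strong contraction,
while $a$ almost projects onto a projective line and then rotates that line by a small
angle. Since $a$ plays ping-pong with $b$ however small the angle is, we can make the
projections of the pieces of the limit set overlap as much as we like.

\begin{proof}
{\em The element $a$.} Fix a transverse pair $(O^+,O^-)$, with $e_1,e_2,V'$ as in
\S~\ref{subsection:pencils}. Identify $L=L(O^+)$ with $\C\cup\infty$ by
$t\mapsto[e_1+te_2]$. Let $O^+_t$ be the flag obtained from $O^+$ by moving $p$ to $t$.
Let $O^-_t$ be the flag obtained from $O^-$ by moving $H$ to $\ker(e_2^*-te_1^*)$. For a
flag $Y$ transverse to $O^\pm$, let $z(Y)\in\C$ be the value of $e_2^*/e_1^*$ at $p(Y)$,
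and let $c(Y)\ne0$ be the point $H(Y)\cap L$.

The hyperplane $\ker e_2^*\in X$ is not $H(O^-)$. Nor is it $H(O^+)$, which contains
$e_2$ because $V'\ne0$. So by the dual of \eqref{equation:generic}, some flag transverse
to $O^\pm$ has $z=0$. It has a compact neighborhood $B$, transverse to $O^\pm$, on which
$|z|<R_0<|c|$ for some constant $R_0$. Then the compact set
$$\lbrace O^+_t:|t|\le R_0\rbrace\cup\lbrace O^-_t:|t|\ge R_0\rbrace$$
is transverse to $B$. Let $A$ be a compact neighborhood of it which is transverse to $B$.

Given $N$ and $R>1$, put $\zeta=e^{2\pi i/N}$ and $\lambda=(1-1/R)\zeta$. Choose $a$ in
the torus of $(O^+,O^-)$ with multiplier $\lambda$, and with $\beta(a)=R$ for all simple
$\beta\ne\alpha$. Up to scale, and with errors $O(1/R)$ uniformly in $n\ge1$, the element
$a^n$ acts on $V$ as $e_1\otimes e_1^*+\lambda^ne_2\otimes e_2^*$, and on the other
$V_\beta$ as the projection to the highest weight space. So as $R\to\infty$,
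\begin{equation}\label{equation:a}
d\bigl(a^nY,\,O^+_{\lambda^nz(Y)}\bigr)\to0,\qquad
d\bigl(a^{-n}Y,\,O^-_{\lambda^{-n}c(Y)}\bigr)\to0
\end{equation}
uniformly in $n\ge1$ and $Y\in B$. In particular, for large $R$ we have
$a^nB\subset\inte A$ for all $n\ne0$.

\medskip\noindent
{\em The element $b$.} Choose $Q$ and $b^-$ in $\inte B$, and put $c_0=c(b^-)$. Let $H_t$
be the hyperplane of $L^*(Q)$ through $t\in L$, and define $t_0$ by
$H_{t_0}=Q\vee O^-_{c_0}$. Choose $b^+\in\inte B$ transverse to $b^-$, with $|z(b^+)|$
different from $0$ and $|t_0|$. Rescale $e_2$ so that $z(b^+)=1$. Then $|t_0|\ne1$ and
$1<R_0<|c_0|$.

Let $b$ be loxodromic with attracting and repelling flags $b^\pm$, and with
$\beta(b)=1/\epsilon$ for every simple $\beta$. For small $\epsilon>0$ we have
$b^nA\subset\inte B$ for all $n\ne0$. Moreover
\begin{equation}\label{equation:b}
z(bv)=1+\epsilon\psi(v)+O(\epsilon^2)
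\end{equation}
locally uniformly in $v\in\mathbb P(V)-H(b^-)$. Here $\psi$ is a multiple of the function
$e_2^*/e_1^*$ belonging to the pair $(b^+,b^-)$. The multiple is nonzero, because $z$ is a
projective coordinate on $L(b^+)$. Likewise $\psi|_L$ is a M\"obius transformation, with
its pole at $c_0$. So for small $\epsilon$, the function $f(t):=z(bt)$ is a M\"obius
transformation of $L$.

\medskip\noindent
{\em The flags $P$ and $P'$.} Put
$$K=\lbrace O^+_t:|t|=1\rbrace\cup\lbrace O^-_{c_0}\rbrace,\qquad
M=\max_{Y\in A}\re\psi(p(Y)).$$
Consider the flags $Y$ which are transverse to $O^\pm$, $Q$ and $K$, and for which
$Q\vee Y$ misses $p(K)$. They form an open dense set, since apart from proper subvarieties
we have only excluded the cases $|c(Y)|=1$, and $Q\vee Y=H_t$ with $|t|=1$. Choose $P$ in
this set near $O^+$, so that $Q\vee P=H_t$ with $|t|<1$. Choose $P'$ in this set so that
the point $t'=z(P')$ of $L$ satisfies $t'\ne c_0$ and $\re\psi(t')>M+1$.

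\medskip\noindent
{\em The group.} We choose $\epsilon$ small, then $N$ large, then $R$ large. By
Theorem~\ref{theorem:DK} the group $\langle a\rangle*\langle b\rangle$ is Borel Anosov. Put
$$s_j=a^jba^{jN},\qquad 1\le j\le N.$$
In a reduced word in the $s_j$, consecutive occurrences of $b^{\pm1}$ are separated by
nonzero powers of $a$. So the $s_j$ freely generate a Borel Anosov group $\Gamma_0$. By
ping-pong, as in Lemma~\ref{lemma:adding}, every flag in $\xi([s_j])$ is $a^jbY$ for some
$Y\in A$, and every flag in $\xi([s_j^{-1}])$ is $a^{-jN}b^{-1}Y$ for some $Y\in A$. By
\eqref{equation:a} and \eqref{equation:b}, as $R\to\infty$ these flags accumulate
respectively only on
\begin{enumerate}
\item[(a)]{flags $O^+_t$ with $1-O(\epsilon)\le|t|\le1+\epsilon(M+1/3)$; and}
\item[(b)]{flags $O^-_t$ at distance $O(\epsilon)$ from $O^-_{c_0}$.}
\end{enumerate}
The constants do not depend on $N$. Thus $\Lambda_0$ lies in as small a neighborhood of
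$K$ as we like. So $P,P',Q$ are transverse to $\Lambda_0$, and $Q\vee P$ and $Q\vee P'$
are free.

As $R\to\infty$ we have $\lambda^{jN}\to1$. So $s_j$ converges up to scale to an
endomorphism of $V$ which kills $V'$, and acts on $L$ by $t\mapsto\zeta^jf(t)$. Hence
$Q\vee s_jP'$ converges to $H_t$, where $t=\zeta^jf(t')$ satisfies
$$1+\epsilon(M+2/3)\le|t|\le1+O(\epsilon).$$
This hyperplane misses the points $p$ of the flags in (a). Since $|t_0|\ne1$ it also
misses those of the flags in (b). This proves (3).

\medskip\noindent
{\em The covering property.} The function $\re\psi$ is not constant on the unit circle of
$L$. Let $J$ be a nondegenerate compact interval in the interior of its range there. Let
$\mathbb A$ be the annulus $\lbrace t:|t|\in1+\epsilon J\rbrace$, and let $C$ be its core
circle. By \eqref{equation:b} and the intermediate value theorem, $|f|$ takes every value
in $1+\epsilon J$ on $C$. So $\mathbb A$ is covered by the rotations of the compact set
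$f(C)\subset f(\inte\mathbb A)$, and for large $N$ we have
$$\mathbb A\subset\bigcup_{j=1}^N\zeta^jf(\inte\mathbb A).$$

Let $\overline Z$ be the compact set of hyperplanes $\ker(e_2^*-te_1^*+\varphi)$, where
$t\in\mathbb A$, and $\varphi$ is a form vanishing on $e_1,e_2$ with $\|\varphi\|\le C_0$.
Let $Z$ be its interior. Choose $C_0$ so large that $H_t\in Z$ for all $t\in C$. Since
$H(Q)=H_{c(Q)}$ and $|c(Q)|>R_0$, this proves (2).

Suppose $H\in\overline Z$ meets $L$ at $t$, and write $t=\zeta^jf(u)$ with
$u\in\inte\mathbb A$. Then $s_j^{-1}H$ tends to $\ker(e_2^*-ue_1^*)\in Z$ as $R\to\infty$,
and the convergence is locally uniform in $H$. So for large $R$, every
$H\in\overline Z$ has $s_j^{-1}H\in Z$ for some $j$. On the other hand, if
$y\in[s_j^{-1}]$ then $H(\xi(y))\notin\overline Z$, since by (b) this hyperplane meets $L$
near $c_0$. Both statements remain true for nearby representations.

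For such a representation and any $H\in Z$, we obtain by induction an infinite positive
word $x$ whose prefixes $\gamma_n$ satisfy $\gamma_n^{-1}H\in Z$. Along a subsequence,
$\gamma_n^{-1}$ converges to a point $y$ of some $[s_j^{-1}]$. If $x$ did not lie on $H$
then $\gamma_n^{-1}H$ would converge along this subsequence to
$H(\xi(y))\notin\overline Z$. So $x$ lies on $H$, which proves (1).
\end{proof}

\subsection{Small copies of the ring}\label{subsection:copies}

We now enlarge $\Gamma_0$ to $\Gamma=\Gamma_0*\langle h_0,\dots,h_{m+1}\rangle$, a free
group of rank $r=N+m+2$. The attracting and repelling flags of $h_i$ will be called $P_i$
and $Q_i$. We call the words
$$h_0,\ \dots,\ h_{m+1},\quad s_1h_{m+1},\ \dots,\ s_Nh_{m+1}$$
{\em letters}. Each letter has the form $l=uh_j$ with $u\in\Gamma_0$, and its {\em target}
is the flag $T(l)=uP_j$. There will be one extra target $Y_*$, which belongs to no letter.

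\medskip\noindent
{\em The flags.} Consider the lists of flags
$$(F;\ P_0,\dots,P_m;\ P_{m+1},Y_*;\ Q_0,\dots,Q_{m+1})$$
with $p(P_i)\in H(F)$ for $i\le m$. They form an irreducible variety. It contains the point
$(F_0;P,\dots,P;P',P';Q,\dots,Q)$, where $F_0$ is obtained from $Q$ by moving $H(Q)$ to
$Q\vee P$. We choose a generic list close to this point.

By Proposition~\ref{proposition:ring}, all the flags of the list are transverse to
$\Lambda_0$, and $Q_i\vee T$ misses $p(\Lambda_0)$ for every $i$ and every target $T$. For
$i\le m$ we also have $L(P_i)\not\subset H(F)$, and $p_\beta(P_i)\notin H_\beta(F)$ for
$\beta\ne\alpha$. Let $E$ be the set of $\Gamma_0$-translates of the $P_i$ and $Q_i$. We
claim that genericity gives in addition:
\begin{enumerate}
\item[(G1)]{the translates of the $P_i$, the $Q_i$ and $Y_*$ are pairwise transverse;}
\item[(G2)]{$Q_i\vee T$ misses $p(E-\lbrace Q_i,T\rbrace)$ for every $i$ and every target
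$T$;}
\item[(G3)]{$F$ is transverse to $E-\lbrace P_0,\dots,P_m\rbrace$; and}
\item[(G4)]{any $m$ of the $m+1$ equations $p(P_i)\in H$, $i\le m$, on $H\in X$ have
independent differentials at $H(F)$.}
\end{enumerate}
These are countably many Zariski open conditions, so it is enough that each can be
satisfied. Since $m\ge2$, two hyperplane sections of $X$ always meet. So any two of
$P_0,\dots,P_m$ can be prescribed arbitrarily, along with $P_{m+1}$, $Y_*$ and the $Q_i$.
Thus (G1) follows from Lemma~\ref{lemma:adding}.

For (G2), let $Y\in E-\lbrace Q_i,T\rbrace$. If $Y$ is a translate of $Q_i$, vary $T$ to
make $Q_i\vee T\ne Q_i\vee Y$. Otherwise fix $T$ and $Y$, with $p(Y)\ne p(T)$ by (G1), and
vary $Q_i$. The map which moves $H(Q_i)$ to $Q_i\vee T$ has one dimensional fibers, so its
image is dense in the divisor of flags whose hyperplane contains $p(T)$. Now apply
\eqref{equation:generic}.

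For a nontrivial translate of one of $P_0,\dots,P_m$, condition (G3) follows from (G1) and
\eqref{equation:generic}. The remaining flags of $E$ vary independently of $F$.

Finally, a linear form vanishing at all points $p(Y)\in H(F)$ is a multiple of the form
defining $H(F)$, since their ratio is holomorphic on $\FF$. So these points span the
cotangent space to $X$ at $H(F)$, which gives (G4).

\medskip\noindent
{\em The group.} The set $\Lambda_0\cup E$ is compact, and the points of $E$ are isolated
in it. Choose small compact neighborhoods $\HH(i,T)$ of the hyperplanes $Q_i\vee T$. Then
choose much smaller compact neighborhoods $B_i^+$ of $P_i$ and $B_i^-$ of $Q_i$, and let the
$h_i$ be high powers as in Lemma~\ref{lemma:adding}. This extends $\rho_0$ to a Borel Anosov
representation of $\Gamma$. For a letter $l=uh_j$ put $B(l)=uB_j^+$.

The boundary of $\Gamma$ is the union of $\partial\Gamma_0$ and the sets
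$\gamma[h_i^{\pm1}]$ for $\gamma\in\Gamma_0$. The map $\xi$ takes the latter into the sets
$\gamma B_i^\pm$, whose diameters are small uniformly in $\gamma$. So by (G2) and
Proposition~\ref{proposition:ring} we may arrange the following.
\begin{enumerate}
\item[(P1)]{A point lying on a hyperplane of $\HH(i,T(l))$ belongs to
$[h_i^{-1}]\cup[l]$. A point lying on a hyperplane of $\HH(i,Y_*)$ belongs to
$[h_i^{-1}]$.}
\item[(P2)]{If $Q'\in B_i^-$ and $Y\in B(l)$ then $Q'\vee Y\in\inte\HH(i,T(l))$, and
$Q'\vee Y_*\in\HH(i,Y_*)$.}
\item[(P3)]{Each $h_i$ takes $Y_*$ and every $B(l)$ into $\inte B_i^+$, and
$\xi([h_i^{\pm1}])\subset\inte B_i^\pm$.}
\item[(P4)]{If $Q'\in B_i^-$ and $Y\in B_j^+$ with $j\le m$, then some round circle in
$L^*(Q')$ lies in $Z$ and separates $Q'\vee Y$ from $H(Q')$. No hyperplane of $Z$ is
free.}
\end{enumerate}
By compactness and Proposition~\ref{proposition:ring}(1), these hold throughout a
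neighborhood $\OO$ of $\rho_0$ consisting of Borel Anosov representations of $\Gamma$.

\begin{lemma}[Visibility]\label{lemma:visibility}
Let $\rho\in\OO$. Let $w$ be a nonempty product of letters, and let $y$ be an infinite
product of letters. The only point other than $w^-$ which lies on $\xi(w^-)\vee\xi(y)$ is
$y$. No point other than $w^-$ lies on $\xi(w^-)\vee Y_*$.
\end{lemma}
\begin{proof}
Suppose that $v\in[h_i^{-1}]$, that $Y\in B(l)$ with $l=uh_j$, and that a point
$x\notin[h_i^{-1}]$ lies on $\xi(v)\vee Y$. Then $x\in[l]$ by (P1) and (P2). So
$l^{-1}x\notin[h_j^{-1}]$. This point lies on $\xi(l^{-1}v)\vee l^{-1}Y$, and
$l^{-1}v\in[h_j^{-1}]$. We call this step {\em peeling off} $l$.

Now let $Y$ be $\xi(y)$ or $Y_*$, and let $x\ne w^-$ lie on $\xi(w^-)\vee Y$. Say $w$ ends
with $h_i$, so that $w^-\in[h_i^{-1}]$. Since $w^nx\to w^+$, we have
$w^nx\notin[h_i^{-1}]$ for some $n>0$. This point lies on $\xi(w^-)\vee w^nY$. By (P3) we
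can peel off the letters of $w^n$ one at a time, and we conclude that
$x\notin[h_i^{-1}]$. If $Y=Y_*$ this contradicts (P1) and (P2). If $Y=\xi(y)$ we go on to
peel off all the letters of $y$, and find that $x=y$.
\end{proof}

Let $\Sigma$ be the semigroup of products of letters whose first letter is one of
$h_0,\dots,h_m$. It generates $\Gamma$ as a group. An element $g=\gamma w\gamma^{-1}$ with
$w\in\Sigma$ and $\gamma\in\Gamma$ is {\em good}. The points $\gamma y$, where $y$ is an
infinite product of letters, are {\em visible} from $g$. They include $g^+$.

Let $g$ be good, with multiplier $\mu$. Take $e_1,e_2$ for the pair
$(\xi(g^+),\xi(g^-))$. They are eigenvectors for simple eigenvalues, so locally we may
choose them holomorphically in $\rho$. For $x\ne g^-$ let $\pi(x)$ be the value of
$e_2^*/e_1^*$ at $p(\xi(x))$, so that $\pi(gx)=\mu\pi(x)$. For a hyperplane
$H=\ker\varphi$ with $\varphi(e_2)\ne0$ put
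$$t=t(\rho,H):=-\varphi(e_1)/\varphi(e_2).$$
Thus $t=0$ exactly when $g^+$ lies on $H$.

\begin{lemma}[Rings and gaps]\label{lemma:local}
Let $g$ be good, let $\rho'\in\OO$, and let $H'$ be a hyperplane which contains
$p(\xi(g^+))$ but not $L(\xi(g^+))$ at $\rho'$. There are a neighborhood $U$ of $g^+$, an
open disk $\DD\subset\C$ containing $0$, and a nonzero $\tau\in\DD$, so that the following
hold for all $(\rho,H)$ close enough to $(\rho',H')$ and all large enough $n$.
\begin{enumerate}
\item{If $t=0$ then $g^+$ is the only point of $U$ on $H$.}
\item{If $t\in\mu^n\partial\DD$ then $H$ is not free.}
\item{If $t=\mu^n\tau$ then no point of $U$ lies on $H$.}
\item{Let $y\ne g^+$ be visible from $g$, and be the attracting point of a good element.
If $g^ny$ lies on $H$, then it is the only point of $U$ on $H$.}
\end{enumerate}
In (4), how close and how large may depend on $y$.
\end{lemma}
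\begin{proof}
There is an $\eta<1$ so that
\begin{equation}\label{equation:pullback}
g^{-n}H=\ker\bigl(e_2^*-t\mu^{-n}e_1^*+O(\eta^n)\bigr),
\end{equation}
where the error is uniform and holomorphic in $(\rho,H)$ near $(\rho',H')$. So for $x$ in a
compact subset of $\partial\Gamma-\lbrace g^-\rbrace$,
\begin{equation}\label{equation:lies}
g^nx\text{ lies on }H\iff t=\mu^n\bigl(\pi(x)+O(\eta^n)\bigr).
\end{equation}

Write $g=\gamma w\gamma^{-1}$ with $w\in\Sigma$. By (P4) applied to $\xi(w^-)$ and
$\xi(w^+)$, there is a disk $\DD\ni0$ so that at $\rho'$ the hyperplanes
$\ker(e_2^*-se_1^*)$ with $s\in\partial\DD$ belong to $\gamma Z$. Since $Z$ is open, (2)
follows from \eqref{equation:pullback}.

By Lemma~\ref{lemma:visibility}, if $y$ is visible then $\pi$ takes the value $\pi(y)$
only at $y$. In particular $\pi$ vanishes only at $g^+$. By the same lemma, at $\rho'$ the
function $\pi$ omits some value $\tau\ne0$. Multiplying by a power of $\mu$, we may assume
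$\tau\in\DD$.

Let $K$ be a compact fundamental set for $\langle g\rangle$ in
$\partial\Gamma-\lbrace g^\pm\rbrace$. For $\rho$ near $\rho'$, the function $|\pi|$ is
bounded on $K$ away from $0$ and $\infty$. Put
$U=\lbrace g^+\rbrace\cup\bigcup_{j\ge j_0}g^jK$ with $j_0$ large. By
\eqref{equation:lies}, if a point of $g^jK$ with $j\ge j_0$ lies on $H$, then
$|t\mu^{-j}|$ is bounded away from $0$ and $\infty$. This proves (1).

Suppose (3) or (4) fails along a sequence with $(\rho,H)\to(\rho',H')$ and $n\to\infty$,
and let $x\in U$ be the offending point. Then $t\mu^{-n}$ tends to $s\ne0$, where $s=\tau$
or $s=\pi(y)$ respectively. So $x\in g^jK$ with $|j-n|$ bounded. Along a subsequence,
$g^{-n}x$ therefore converges to a point $x_\infty\ne g^-$, and $\pi(x_\infty)=s$ at
$\rho'$. In case (3) this is impossible.

In case (4) it forces $x_\infty=y$. Both $y$ and $g^{-n}x$ lie on $g^{-n}H$. By
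\eqref{equation:pullback} this hyperplane converges to $\xi(g^-)\vee\xi(y)$, which does
not contain $L(\xi(y))$. Apply (1) to the good element with attracting point $y$. It shows
that eventually $g^{-n}x=y$, a contradiction.
\end{proof}

\subsection{Alignments}

One expects a hyperplane of $X$ to pass through $m$ given points, but not through $m+1$.

\begin{definition}[Alignment]
An {\em alignment} at $\rho\in\OO$ consists of a flag $F$, and good elements
$g_0,\dots,g_m$ with distinct attracting points, so that
\begin{enumerate}
\item{the points lying on $H(F)$ are exactly the $g_i^+$, and $H(F)$ contains none of the
lines $L(\xi(g_i^+))$;}
\item{$H_\beta(F)$ misses $p_\beta(\xi(\partial\Gamma))$ for all $\beta\ne\alpha$; and}
\item{any $m$ of the functions $t_0,\dots,t_m$ attached to the $g_i$ are local coordinates
on $X$ at $H(F)$.}
\end{enumerate}
\end{definition}

Given an alignment, the equations $t_1=\dots=t_m=0$ determine a hyperplane near $H(F)$ as a
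holomorphic function of the representation. The value of $t_0$ on this hyperplane is a
holomorphic function $\delta$ of the representation, the {\em defect} of the alignment.

Let $U_i$ be the neighborhoods of the $g_i^+$ from Lemma~\ref{lemma:local}. If we perturb
$\rho$ and $H(F)\in X$ slightly, then by compactness only points of $\bigcup U_i$ can lie on
the new hyperplane. The new hyperplane belongs to a flag near $F$, since $\FF\to X$ is a
submersion, and this flag still satisfies (2). We use these remarks without further
comment. With Lemma~\ref{lemma:local}(1), they show that an alignment persists at all nearby
representations with $\delta=0$.

\begin{lemma}\label{lemma:first}
In \S~\ref{subsection:copies} we may arrange that $(F;h_0,\dots,h_m)$ is an alignment at
$\rho_0$.
\end{lemma}
\begin{proof}
Condition (3) is (G4). If the $B_i^\pm$ are small, then the choice of $F$ and (G3) give
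(2), and show that only points of $[h_0]\cup\dots\cup[h_m]$ lie on $H(F)$. For $i\le m$ the
hyperplane $H(F)$ contains $p(P_i)$ but not $L(P_i)$. So if $h_i$ is a high enough power,
then $h_i^{-n}H(F)\in\HH(i,P_i)$ for all $n\ge1$, as in \eqref{equation:pullback}. A point
of $[h_i]$ other than $h_i^+$ is $h_i^nx$ with $n\ge1$ and
$x\notin[h_i]\cup[h_i^{-1}]$. By (P1) it does not lie on $H(F)$.
\end{proof}

Let $\delta_1$ be the defect of this alignment. It depends only on the $h_i$. Its
differential is nonzero, since by conjugating $h_0$ we can move $p(P_0)$ along $L(P_0)$,
transversely to $H(F)$.

We may make the representation Zariski dense by perturbing only the $s_j$. Indeed, the
condition that $\Ad(\Gamma_0)$ spans $\textnormal{End}_\C(\mathfrak g)$ over $\R$ is real
Zariski open. It is nonempty because $G$ has dense subgroups on two generators
\cite{Kuranishi}. An infinite group with this property is Zariski dense, because the Lie
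algebra of its Zariski closure is a nonzero invariant real subspace of $\mathfrak g$.

Near a Zariski dense character, $\XX(\Gamma)$ is a complex manifold of dimension
$$D=(r-1)\dim G,$$
over which $\Hom(\Gamma,G)$ is a principal $\Ad(G)$-bundle; see e.g.\/ \cite{Sikora}. Let
$S\subset\OO$ be the image of a small holomorphic local section through our perturbed
representation. Its points are Zariski dense. The locus $\delta_1=0$ is locally invariant
under conjugation, so $d\delta_1$ is nonzero on $S$, and
$S_1=S\cap\lbrace\delta_1=0\rbrace$ is a smooth hypersurface. We take $S$ so small that the
alignment persists on $S_1$.

For $w\in\Sigma$ let $\mu_w$ be the multiplier, put $\ell_w=-\log|\mu_w|$, and define
$$\theta_w=\frac{d\log\mu_w}{\ell_w}-\frac{d\log\mu_{h_1}}{\ell_{h_1}}.$$
This is a continuous complex linear $1$-form, with real part
$-d\log(\ell_w/\ell_{h_1})$. Note that $\theta_{h_0}$ vanishes nowhere on $S_1$, since we
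can change the multiplier of $h_0$ without changing its fixed flags.

The next lemma is a form of marked length rigidity; compare Dal'Bo--Kim \cite{DalBo_Kim}.

\begin{lemma}\label{lemma:span}
At some point of $S_1$, the forms $\theta_w$ with $w\in\Sigma$ span the cotangent space of
$S_1$.
\end{lemma}
\begin{proof}
Choose a point where the real span of the forms $\re\theta_w$ has the largest dimension.
Suppose it is not the whole real cotangent space. By the constant rank theorem there is a
nonconstant path in $S_1$ on which all the ratios $\ell_w/\ell_{h_1}$ are constant. Let
$\rho$ and $\rho'$ be on this path. Then the Jordan projections of the semigroup
$(\rho,\rho')(\Sigma)\subset G\times G$ lie in a hyperplane.

Benoist's theorem \cite{Benoist} says that the Jordan projections of a Zariski dense
subsemigroup of a connected linear real semisimple group span a closed cone with nonempty
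interior. So our semigroup is not Zariski dense. Its Zariski closure is a group, so it
contains $(\rho,\rho')(\Gamma)$, and its Lie algebra projects onto both factors. Since
$\mathfrak g$ is simple over $\R$, this Lie algebra is the graph of a real automorphism of
$\mathfrak g$, which conjugates $\Ad\,\rho$ to $\Ad\,\rho'$.

The outer automorphism group of $\mathfrak g$ and the center of $G$ are finite. So, given
$\rho$, there are only finitely many possibilities for $\rho'$ up to conjugacy. This is a
contradiction, since distinct points of $S$ are not conjugate.
\end{proof}

\begin{proposition}[Many alignments]\label{proposition:many}
At some $\rho_*\in S$ there are $D$ alignments whose defects $\delta_1,\dots,\delta_D$ are
local coordinates on $S$.
\end{proposition}
\begin{proof}
Let $\rho_1$ be the point given by Lemma~\ref{lemma:span}. Choose
$w_1,\dots,w_{D-1}\in\Sigma$, with $w_1=h_0$, so that the $\theta_{w_i}$ are a basis of the
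cotangent space of $S_1$ at $\rho_1$. Put $w_D=h_0$. By induction on $j\le D$ we find a point
$\rho_j\in S$ with $j$ alignments, so that
\begin{enumerate}
\item[(a)]{$d\delta_1,\dots,d\delta_j$ are independent at $\rho_j$, so that the defects cut
out a submanifold $S_j\subset S$ near $\rho_j$;}
\item[(b)]{$\theta_{w_j},\dots,\theta_{w_{D-1}}$ are a basis of the cotangent space of $S_j$
at $\rho_j$; and}
\item[(c)]{in the last alignment $(F;g_0,\dots,g_m)$, the elements $g_0$ and $g_1$ are
conjugate to $w_j$ and $h_1$ respectively.}
\end{enumerate}
This holds for $j=1$. Suppose it holds for some $j<D$.

Write $g_0=\gamma w_j\gamma^{-1}$, and let $l$ be a letter other than the first letter of
$w_j$. Then $y_0=\gamma lw_{j+1}^+$ is visible from $g_0$, is different from $g_0^+$, and is
the attracting point of a conjugate of $w_{j+1}$. In the same way choose $y_1\ne g_1^+$
visible from $g_1$, which is the attracting point of a conjugate of $h_1$. Let $\mu_i$,
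$\pi_i$, $t_i$ be the functions attached to $g_i$. The numbers $\pi_i(y_i)$ are nonzero, and
holomorphic in $\rho$. Let $\ell_i$ be the value of $-\log|\mu_i|$ at $\rho_j$, and for large
$n$ put $n'=\lfloor n\ell_0/\ell_1\rfloor$. We look for $\rho\in S_j$ near $\rho_j$, and
$H\in X$ near $H(F)$, so that the points
\begin{equation}\label{equation:points}
g_0^ny_0,\quad g_1^{n'}y_1,\quad g_2^+,\ \dots,\ g_m^+
\end{equation}
all lie on $H$.

The pairs $(\rho,H)$ with $\rho\in S_j$ and $t_2=\dots=t_m=0$ form a manifold with local
coordinates $(\rho,t_1)$. On this manifold $t_0$ vanishes where $t_1$ does, because
$\delta_j=0$. By condition (3) for an alignment, $t_0=ut_1$ with $u$ holomorphic and nowhere
zero. By \eqref{equation:lies} the first two points of \eqref{equation:points} lie on $H$
exactly when
$$ut_1=\mu_0^n\bigl(\pi_0(y_0)+o(1)\bigr),\qquad
t_1=\mu_1^{n'}\bigl(\pi_1(y_1)+o(1)\bigr).$$
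Here the errors are holomorphic, and tend to $0$ uniformly on a fixed neighborhood of
$(\rho_j,0)$ as $n\to\infty$. By Rouch\'e's theorem the second equation has a unique small
solution $t_1$, which is holomorphic in $\rho$ on a fixed ball about $\rho_j$ in $S_j$. The
first equation then becomes
$$\mu_0^n\,\mu_1^{-n'}\,v_n=1,$$
where $v_n$ is holomorphic on this ball, and converges uniformly to a function bounded away
from $0$ and $\infty$.

By the choice of $n'$, the modulus of the left side at $\rho_j$ is bounded away from $0$ and
$\infty$. Define
$$\Phi_n=\frac1{n\ell_0}\log\bigl(\mu_0^n\,\mu_1^{-n'}\,v_n\bigr),$$
using the branch whose imaginary part at $\rho_j$ is in $[0,2\pi)$. Then $\Phi_n$ converges
locally uniformly to
$$\Phi=\frac1{\ell_0}\log\frac{\mu_0}{\mu_0(\rho_j)}
-\frac1{\ell_1}\log\frac{\mu_1}{\mu_1(\rho_j)}.$$
At $\rho_j$ we have $\Phi=0$, and $d\Phi=\theta_{w_j}\ne0$ by (b) and (c). So by Hurwitz's
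theorem $\Phi_n$ has zeros converging to $\rho_j$, and at these zeros $d\Phi_n$ converges to
$\theta_{w_j}$. Let $\rho_{j+1}$ be such a zero, for large $n$.

The first $j$ alignments persist at $\rho_{j+1}$. By parts (1) and (4) of
Lemma~\ref{lemma:local}, the points \eqref{equation:points} are the only points on the
hyperplane we have found. They are attracting points of good elements. The remaining
requirements for an alignment are open, and they hold because these points are close to the
$g_i^+$. So we have a new alignment, and it satisfies (c).

On $S_j$ near $\rho_{j+1}$, its defect $\delta_{j+1}$ is a nowhere zero multiple of
$1-\mu_0^n\mu_1^{-n'}v_n$, and hence of $\Phi_n$. This gives (a). As $n\to\infty$ the tangent
space to $S_{j+1}$ at $\rho_{j+1}$ converges to the kernel of $\theta_{w_j}$ in the tangent
space to $S_j$ at $\rho_j$. This gives (b).
\end{proof}

\subsection{Proof of Theorems~\ref{theorem:islands} and~\ref{theorem:locking}}

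Identify $\Gamma$ with $F_r$. Let $\rho_*$ be as in Proposition~\ref{proposition:many}, and
put $k_0=r+D$.

\medskip\noindent
{\em The wall.} The $j$th alignment gives $m+1$ functions $t_{j,i}(\rho,H_j)$. Let
$\mu_{j,i}$, $\DD_{j,i}$ and $\tau_{j,i}$ be the corresponding multipliers, disks and points
from Lemma~\ref{lemma:local}. Regard the $t_{j,i}$ as functions of
$$q=(\rho,H_1,\dots,H_D)\in S\times X^D.$$
They all vanish at the point $q_*$ given by $\rho_*$ and the hyperplanes of the alignments.
For each $j$ the functions $t_{j,1},\dots,t_{j,m}$ are coordinates on the $j$th copy of $X$,
and where they vanish we have $t_{j,0}=\delta_j$. So the $t_{j,i}$ together are local
coordinates on $S\times X^D$ at $q_*$.

Fix a small closed polydisk $\Pi$ about $q_*$ in these coordinates, and put
$$W_n=\lbrace q\in\Pi:\ t_{j,i}\in\mu_{j,i}^n\DD_{j,i}\text{ for all }j,i\rbrace.$$
These sets shrink to $q_*$. So for large $n$, the set $W_n$ is open, with compact closure in
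the interior of $\Pi$. At a point of $\partial W_n$ some $t_{j,i}$ belongs to
$\mu_{j,i}^n\partial\DD_{j,i}$. By Lemma~\ref{lemma:local}(2), {\em at every point of
$\partial W_n$, some $H_j$ is not free for $\rho$.}

\medskip\noindent
{\em A point inside.} For large $n$ the map with coordinates $\mu_{j,i}^n\tau_{j,i}$ takes
$\Pi$ into itself, so it has a fixed point $(\rho,H_1,\dots,H_D)$. This point belongs to
$W_n$. By Lemma~\ref{lemma:local}(3) every $H_j$ is free. So $H_j$ is the hyperplane of a
flag $Y_j$ which is transverse to the limit set of $\rho$.

Let $k\ge k_0$, and write $F_k=\Gamma*\langle c_1,\dots,c_{k-r}\rangle$. Choose generic
attracting and repelling flags for $c_j$, close to $Y_j$ if $j\le D$, and close to $Y_1$
otherwise. Lemma~\ref{lemma:adding} extends $\rho$ to a Borel Anosov representation
$\sigma_n$ of $F_k$. Since $W_n$ is open, we may assume that
$$q(\sigma):=\bigl(\sigma|_\Gamma,\ H(\xi(c_1^+)),\ \dots,\ H(\xi(c_D^+))\bigr)$$
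belongs to $W_n$ for $\sigma=\sigma_n$.

\medskip\noindent
{\em No way out.} Take a path in $\An_{\lbrace\alpha\rbrace}(k)$ starting at $\sigma_n$. As
long as the character of the restriction to $\Gamma$ stays in the open image of $S$, we can
conjugate the path continuously so that this restriction lies in $S$. Then $q(\sigma)$ moves
continuously in $S\times X^D$. Since $c_j^+\notin\partial\Gamma$, no point of
$\partial\Gamma$ ever lies on $H(\xi(c_j^+))$. So $q(\sigma)$ never meets $\partial W_n$.

The closure of $W_n$ projects to a compact subset of $S$, so the character never leaves the
image of $S$ either. Thus $q(\sigma)$ stays in $W_n$ along the whole path. Components of
$\An_{\lbrace\alpha\rbrace}(k)$ are path connected, and $W_n$ shrinks to $q_*$. This proves
Theorem~\ref{theorem:locking}.

\medskip\noindent
{\em Changes of basis.} Take $k_0$ large enough for every simple root, and choose
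$\alpha\in\Theta$. Let $\mathcal C_n$ be the component of $\An_\Theta(k)$ containing
$\sigma_n$. Suppose these components fall into finitely many orbits. After passing to a
subsequence, there are a component $\mathcal C$ and automorphisms $\phi_n$ of $F_k$ with
$\sigma\circ\phi_n\in\mathcal C_n$ for all $\sigma\in\mathcal C$. By what we have just
proved,
$$\textnormal{tr}_V\,\sigma(\phi_n(h_0))\longrightarrow\textnormal{tr}_V\,\rho_*(h_0)
\quad\text{for every }\sigma\in\mathcal C,$$
and the multipliers of these elements converge too.

The Anosov inequality, applied to powers of an element, shows that $-\log|\mu|$ is at least
a positive constant times its cyclically reduced length. So the elements $\phi_n(h_0)$ lie in
finitely many conjugacy classes. Along a subsequence they are all conjugate to one element
$\gamma$, and then $\textnormal{tr}_V\,\sigma(\gamma)$ is constant on the open set
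$\mathcal C$. But $\gamma$ belongs to a basis of $F_k$, so $\sigma\mapsto\sigma(\gamma)$ is an
open map to $G$, and $\textnormal{tr}_V$ is not constant on any open subset of $G$. This
contradiction proves Theorem~\ref{theorem:islands}. \qed

\medskip

We have not estimated $k_0$, and the argument says nothing about small $k$, since it uses a
new generator for each parameter of $\Gamma$. It also does not bound the new generators,
which can be replaced by higher powers. This leaves two questions open.

\begin{question}
Is the space of Anosov representations of $F_2$ in $\SL(3,\C)$ connected? Can a component of
$\An_\Theta(k)$ have relatively compact image in $\XX(F_k)$?
\end{question}

\begin{thebibliography}{99}
\bibitem{BKR}
P. Barrientos, Y. Ki and A. Raibekas,
\emph{Symbolic blender-horseshoes and applications}, arXiv:1211.7088
\bibitem{Benoist}
Y. Benoist,
\emph{Propri\'et\'es asymptotiques des groupes lin\'eaires},
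Geom. Funct. Anal. {\bf 7} (1997), 1--47
\bibitem{BPS}
J. Bochi, R. Potrie and A. Sambarino,
\emph{Anosov representations and dominated splittings},
J. Eur. Math. Soc. {\bf 21} (2019), 3343--3414
\bibitem{Bonatti_Diaz}
C. Bonatti and L. D\'\i az,
\emph{Persistent nonhyperbolic transitive diffeomorphisms},
Ann. of Math. (2) {\bf 143} (1996), 357--396
\bibitem{Calegari}
D. Calegari,
\emph{Wiggle Island}, arXiv:2205.11442
\bibitem{CKW}
D. Calegari, S. Koch and A. Walker,
\emph{Roots, Schottky semigroups, and a proof of Bandt's Conjecture},
Ergodic Theory Dynam. Systems {\bf 37} (2017), 2487--2555
\bibitem{Chuckrow}
V. Chuckrow,
\emph{On Schottky groups with applications to Kleinian groups},
Ann. of Math. (2) {\bf 88} (1968), 47--61
\bibitem{DalBo_Kim}
F. Dal'Bo and I. Kim,
\emph{A criterion of conjugacy for Zariski dense subgroups},
C. R. Acad. Sci. Paris S\'er. I Math. {\bf 330} (2000), 647--650
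\bibitem{Dey_Kapovich}
S. Dey and M. Kapovich,
\emph{Klein--Maskit combination theorem for Anosov subgroups: free products},
Math. Z. {\bf 305} (2023); arXiv:2205.03919
\bibitem{GST}
S. Gonchenko, L. Shilnikov and D. Turaev,
\emph{On models with non-rough Poincar\'e homoclinic curves},
Phys. D {\bf 62} (1993), 1--14
\bibitem{GW_invariants}
O. Guichard and A. Wienhard,
\emph{Topological invariants of Anosov representations},
J. Topol. {\bf 3} (2010), 578--642
\bibitem{GW}
O. Guichard and A. Wienhard,
\emph{Anosov representations: domains of discontinuity and applications},
Invent. Math. {\bf 190} (2012), 357--438
\bibitem{KLP}
M. Kapovich, B. Leeb and J. Porti,
\emph{Anosov subgroups: dynamical and geometric characterizations},
Eur. J. Math. {\bf 3} (2017), 808--898
\bibitem{Kassel_Nolte}
F. Kassel and A. Nolte,
\emph{Topological aspects of Anosov representations}, arXiv:2612.51195
\bibitem{Kim_Kuessner}
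S. Kim and T. Kuessner,
\emph{On boundary maps of Anosov representations of a surface group to $\SL(3,\R)$},
arXiv:1610.04016
\bibitem{Kuranishi}
M. Kuranishi,
\emph{On everywhere dense imbedding of free groups in Lie groups},
Nagoya Math. J. {\bf 2} (1951), 63--71
\bibitem{Labourie}
F. Labourie,
\emph{Anosov flows, surface groups and curves in projective space},
Invent. Math. {\bf 165} (2006), 51--114
\bibitem{Maskit}
B. Maskit,
\emph{A characterization of Schottky groups},
J. Analyse Math. {\bf 19} (1967), 227--230
\bibitem{Sikora}
A. Sikora,
\emph{Character varieties},
Trans. Amer. Math. Soc. {\bf 364} (2012), 5173--5208
\bibitem{Stecker_Treib}
F. Stecker and N. Treib,
\emph{Domains of discontinuity in oriented flag manifolds}, arXiv:1806.04459
\bibitem{Wienhard}
A. Wienhard,
\emph{Representations and geometric structures}, arXiv:1602.03480
\end{thebibliography}
\end{document}
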